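\documentclass[10pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\mathrm e}
\newcommand{\weight}{\mathbf w}
\newcommand{\reg}{\mathcal R}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}

\title{The Number of Latin Rectangles and Latin Squares\\ via a Resummed Expansion of the Permanent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the graphical expansion of the permanent around the constant doubly stochastic matrix. Its chains and cycles can be summed, through an Ornstein-Zernike equation, into a Gaussian measure. All other graphs then combine into a single expectation, which we bound without expanding it.

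As a consequence, we obtain an asymptotic formula for the number of $k\times n$ Latin rectangles for all $k\le n-n^{9/10}$. It contains the conjecture of Godsil and McKay, and it shows how their formula must be corrected when $k$ is proportional to $n$. We also determine the logarithm of the number of Latin squares of order $n$ up to $O(n^{9/10}\log^{3/2}n)$. The classical bounds leave a gap of order $n\log^2n$.\\

\noindent\emph{Keywords}: Latin rectangles, Latin squares, permanents, graphical expansions, Ornstein-Zernike equation, entropy.\\

\noindent\emph{MSC 2020}: 05A16, 05B15, 15A15, 60C05.
\end{abstract}

\section{Introduction and main results}

A $k\times n$ \emph{Latin rectangle} is an array whose $k$ rows are permutations of $\{1,\dots,n\}$ and in which no column repeats a symbol. Let $L(k,n)$ be the number of such arrays, and let $L(n)=L(n,n)$ be the number of \emph{Latin squares}. The problem of finding the asymptotics of $L(k,n)$ goes back to Erd\H os and Kaplansky~\cite{EK46}, who solved it for $k<(\log n)^{3/2-\varepsilon}$. Yamamoto~\cite{Yam51} reached $k<n^{1/3-\varepsilon}$ and Stein~\cite{Ste78} reached $k=o(n^{1/2})$. Godsil and McKay~\cite{GM90} proved that
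\begin{equation}\label{eq:GM}
L(k,n)\sim (n!)^k\Big(\frac{(n)_k}{n^k}\Big)^n\Big(1-\frac kn\Big)^{-n/2}\e^{-k/2},\qquad (n)_k:=\frac{n!}{(n-k)!},
\end{equation}
for $k=o(n^{6/7})$, and they conjectured the same for $k=O(n^{1-\delta})$ with any $\delta>0$. Leckey, Liebenau and Wormald have announced a formula for $k$ up to about $n/\log^3n$. We know of no earlier result that allows $k$ to be proportional to $n$.

Less is known about squares. The standard estimates~\cite[Chapter~17]{vLW},
\begin{equation}\label{eq:classical}
\frac{(n!)^{2n}}{n^{n^2}}\le L(n)\le\prod_{d=1}^n(d!)^{n/d},
\end{equation}
differ by a factor $\exp(\Theta(n\log^2n))$. The same factor is a familiar loss in the study of random Latin squares~\cite{MW99,KS18}. Timashov~\cite{Tim02} conjectured an asymptotic formula for $L(n)$ (see also~\cite{MW05}), which up to a factor polynomial in $n$ reads $n^{n^2}(2\pi n)^{3n/2}\e^{-2n^2-n/2}$.

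Both questions concern permanents, since the number of ways to add a row to a rectangle is the permanent of a matrix of zeros and ones. That permanent has an expansion in graphs, but the terms are hard to control one by one. Our strategy resembles that in the work of Jansen, Kolesnikov and Matzke~\cite{JKM} on the direct-connectedness function in continuum percolation. They split each graph of their expansion into a \emph{core}, which is organized along pivotal points, and a \emph{shell}. They sum the cores to a probability, and they estimate the shells only after summing them. In our setting, the core consists of the chains and cycles of the expansion and sums to a Gaussian measure. The shell becomes an expectation under that measure.

We now state our results.

\begin{theorem}[Latin rectangles]\label{thm:rect}
Uniformly for $1\le k\le n-n^{9/10}$,
\[
L(k,n)=(n!)^k\Big(\frac{(n)_k}{n^k}\Big)^n\Big(1-\frac kn\Big)^{-(n-1)/2}
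\exp\Big(-\frac k2+\frac{k}{3n}-\frac{k}{12(n-k)}+O\big(n^{-1/10}\log^{10}n\big)\Big).
\]
\end{theorem}

\begin{theorem}[Latin squares and nearly complete rectangles]\label{thm:square}
As $n\to\infty$,
\[
\log L(n)=n^2\log n-2n^2+\frac{3n}2\log(2\pi n)-\frac n2+O\big(n^{9/10}\log^{3/2}n\big).
\]
Moreover, uniformly for $1\le j\le n^{9/10}$,
\[
\log L(n-j,n)=\log L(n)-n\log\frac{(j!)^2}{j^j}+O\big(n^{9/10}\log^{3/2}n\big).
\]
\end{theorem}

Let $J$ be the $n\times n$ matrix with all entries $1/n$. We call a real $n\times n$ matrix \emph{centered} if its row sums and column sums vanish, and we write $\|\cdot\|$ for the Euclidean operator norm. The resummation gives the following inequality.

\begin{theorem}[Permanents near the constant matrix]\label{thm:per}
There are absolute constants $\rho_0>0$ and $C$ such that every centered $D$ with $\|D\|\le\rho\le\rho_0$ satisfies
\[
|\per(J+D)|\le5\,\frac{n!}{n^n}\exp\Big(\frac12\tr D^TD+Cn\rho^3\Big).
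\]
\end{theorem}

Theorem~\ref{thm:per} is proved in Section~\ref{sec:per}, Theorem~\ref{thm:rect} in Section~\ref{sec:rect}, and Theorem~\ref{thm:square} in Section~\ref{sec:square}. Some remarks on these statements follow.
\begin{itemize}
\item Theorem~\ref{thm:rect} implies~\eqref{eq:GM} for all $k=o(n)$, and hence the Godsil-McKay conjecture. If $k/n\to x\in(0,1)$, then $L(k,n)$ divided by the right-hand side of~\eqref{eq:GM} tends to $\sqrt{1-x}\,\exp\big(\frac x3-\frac{x}{12(1-x)}\big)<1$.
\item Theorem~\ref{thm:square} confirms Timashov's prediction up to a factor $\e^{o(n)}$. Most of the gain over~\eqref{eq:classical} lies in the upper bound. Multiplying the inequality of Gurvits~\cite{Gur08} over the rows already gives the lower bound up to $\e^{O(n)}$.
\item We do not obtain a formula with relative error $o(1)$ when $n-k<n^{9/10}$. In particular, we do not prove Timashov's conjecture in full; see Section~\ref{sec:open}.
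\end{itemize}

\paragraph{Outline of the paper.} Section~\ref{sec:notation} collects notation and the inequalities we quote. Section~\ref{sec:graphs} derives the graphical expansion and computes its first terms. The resummation, which is the main step, is carried out in Section~\ref{sec:resum}. Section~\ref{sec:rect} applies it to the first $n-n^{9/10}$ rows, and Section~\ref{sec:square} treats the remaining ones. Related work is discussed in Section~\ref{sec:discussion}.

\section{Fixing notation}\label{sec:notation}

\subsection{General notation}
We write $[n]=\{1,\dots,n\}$. The letters $C,c$ denote positive absolute constants that may change from line to line, and the constants implied by $O(\cdot)$ are absolute as well. In asymptotic statements, $n$ is assumed to be large. For a centered matrix $D$, we put $\tau=\tr D^TD$, and $\rho>0$ denotes an upper bound on $\|D\|$. Thus $\tau\le n\rho^2$.

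\subsection{Rectangles and permanents}
Let $\reg_d$ be the set of $n\times n$ matrices of zeros and ones with all row and column sums equal to $d$. Each $A\in\reg_d$ with $d\geq1$ has an associated centered matrix $D=A/d-J$. The entries of $D$ are $\tau/n$ and $-1/n$, where $\tau=n/d-1$. A direct computation gives
\begin{equation}\label{eq:entries}
|D_{ij}|\le\frac1d,\qquad\sum_j|D_{ij}|\le2,\qquad\sum_jD_{ij}^2=\frac\tau n,\qquad\sum_{i,j}D_{ij}^3=\frac{\tau(\tau-1)}n,
\end{equation}
and the same holds for $D^T$.

We identify the rows of a $k\times n$ Latin rectangle with permutation matrices $P_1,\dots,P_k$. The \emph{leftover} of the rectangle is $A=nJ-\sum_iP_i\in\reg_{n-k}$, and there are $\per A$ ways to add a row. With $L(0,n)=1$, this gives
\begin{equation}\label{eq:step}
\frac{L(n-d+1,n)}{L(n-d,n)}=\E[\per A],
\end{equation}
where $A$ is the leftover of a uniformly random $(n-d)\times n$ rectangle.

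For $A\in\reg_d$, the theorems of Egorychev and Falikman~\cite{Ego81,Fal81}, of Bregman~\cite{Bre73} and of Schrijver~\cite{Sch98} state that
\begin{equation}\label{eq:known}
d^n\frac{n!}{n^n}\le\per A\le(d!)^{n/d},\qquad\per A\ge\e^{n\beta(d)},\quad\text{where }\beta(d):=\log\frac{(d-1)^{d-1}}{d^{d-2}}
\end{equation}
and $\beta(1)=0$. Expanding the logarithm and telescoping, respectively, we find
\begin{equation}\label{eq:beta}
\beta(d)\ge\log d-1+\frac1{2d},\qquad\sum_{d=1}^j\beta(d)=\log\frac{(j!)^2}{j^j}.
\end{equation}
Let $F(B)$ be the number of ways to write $B\in\reg_k$ as an ordered sum of permutation matrices. We remove these matrices one at a time and use the first two bounds in~\eqref{eq:known}, together with $d!\le\e\sqrt d\,(d/\e)^d$. This yields
\begin{equation}\label{eq:flat}
F(B)\le\e^{Cn\log^2n}F(B')\qquad\text{for all }B,B'\in\reg_k.
\end{equation}

\subsection{Probabilistic inequalities}
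Besides Hoeffding's inequality, we use the following results.

\paragraph{The Maurey-Pisier inequality \cite{Pis86}.} If $\gamma$ is a standard Gaussian vector and $V$ is smooth with $\E|V(\gamma)|<\infty$, then
\begin{equation}\label{eq:MP}
\E\exp\big(V(\gamma)-\E V(\gamma)\big)\le\E\exp\big(\tfrac{\pi^2}8|\nabla V(\gamma)|^2\big).
\end{equation}

\paragraph{Talagrand's inequality \cite{Tal95}.} A convex $1$-Lipschitz function of independent $[0,1]$-valued variables deviates from its median by $s$ or more with probability at most $4\e^{-s^2/4}$.

\paragraph{The matrix Bernstein inequality \cite{Tro12}.} Let $Y_i$ be independent real $n\times n$ matrices with mean zero and $\|Y_i\|\le1$. If $\sum_i\E Y_iY_i^T$ and $\sum_i\E Y_i^TY_i$ have norm at most $v$, then
\begin{equation}\label{eq:Bernstein}
\p\Big(\Big\|\sum_iY_i\Big\|\ge s\Big)\le2n\exp\Big(-\frac{s^2}{2v+2s/3}\Big).
\end{equation}

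\paragraph{Entropy.} We write $\Ent$ for Shannon entropy. For exchangeable variables $W_1,W_2,\dots$, the ratio $\Ent(W_1,\dots,W_j)/j$ is non-increasing in $j$~\cite{Han78}. If $W$ takes values in a finite set $\Omega$ and $f>0$, then Jensen's inequality gives
\begin{equation}\label{eq:Gibbs}
\E\log f(W)\le\log|\Omega|-\Ent(W)+\log\Big(\frac1{|\Omega|}\sum_{w\in\Omega}f(w)\Big).
\end{equation}

\section{Fixing ideas: The graphical expansion of a permanent}\label{sec:graphs}

Let $D$ be centered. We denote by $S_\ell$ the sum of the permanents of all $\ell\times\ell$ submatrices of $D$, with $S_0=1$, and we set
\[
Z(t):=\sum_{\ell=0}^nS_\ell\,t^\ell .
\]
Throughout, $U$ is a random variable with density $u^n\e^{-u}/n!$ on $(0,\infty)$.

\begin{observation}[From $Z$ to the permanent]\label{obs:gamma}
We have $\per(J+D)=\frac{n!}{n^n}\,\E[Z(n/U)]$.
\end{observation}
\begin{proof}
Multilinearity gives $\per(J+D)=\sum_\ell S_\ell\,(n-\ell)!/n^{n-\ell}$, and $\E[(n/U)^\ell]=n^\ell/(n)_\ell$ for $\ell\le n$.
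\end{proof}

A pair $G=(\pi,\pi')$ of partitions of $[\ell]$ defines a bipartite multigraph. Its vertices are the blocks of $\pi$ and the blocks of $\pi'$, and each $e\in[\ell]$ is an edge joining the two blocks that contain $e$. We give $G$ the weight
\[
\weight(G):=\prod_{v\in V(G)}(-1)^{\deg v-1}(\deg v-1)!\ \sum_{x\colon V(G)\to[n]}\ \prod_{vv'\in E(G)}D_{x(v)x(v')},
\]
where in the last product $v$ is the endpoint that belongs to $\pi$.

\begin{prop}[Graphical expansion]\label{prop:graphs}
Near $t=0$, we have $\log Z(t)=\sum_{\ell\ge2}b_\ell t^\ell$, where $\ell!\,b_\ell$ is the sum of $\weight(G)$ over the connected $G$ with edge set $[\ell]$ and minimum degree at least two.
\end{prop}
\begin{proof}
The number $\ell!\,S_\ell$ is the sum of $\prod_{e\in[\ell]}D_{i(e)j(e)}$ over all injective maps $i,j\colon[\ell]\to[n]$. We remove both injectivity constraints by M\"obius inversion in the lattice of partitions. This gives $\ell!\,S_\ell=\sum_G\weight(G)$, where $G$ runs over all pairs of partitions of $[\ell]$. The weight is multiplicative over connected components, so the exponential formula shows that only connected graphs appear in $\log Z$. Since $D$ is centered, a graph with a vertex of degree one has weight zero.
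\end{proof}

\begin{lemma}[The low orders]\label{lem:low}
Let $A\in\reg_d$ and $D=A/d-J$. Then
\[
b_2=\frac\tau2,\qquad b_3=\frac{2\tau(\tau-1)}{3n},\qquad b_4=\frac14\tr(D^TD)^2-\frac{3\tau^2}{2n}+O\Big(\frac n{d^3}\Big),
\]
and $b_\ell=O(n\rho^\ell+nd^{-3})$ for $\ell\le30$.
\end{lemma}
\begin{proof}
For $\ell=2$ and $\ell=3$, the only graph is a multiple edge. It contributes $\frac12\sum D_{ij}^2$ and $\frac46\sum D_{ij}^3$, respectively. For $\ell=4$, there are three kinds of graphs:
\begin{itemize}
\item six four-cycles, each of weight $\tr(D^TD)^2$;
\item six graphs made of two double edges with a common vertex, each of weight $-6\tau^2/n$;
\item the quadruple edge, of weight $36\sum D_{ij}^4$.
\end{itemize}
The three formulas now follow from~\eqref{eq:entries}.

For the last claim, consider the sum over $x$ in $\weight(G)$, and let $\kappa\geq1$ be the number of edges of $G$ outside a spanning tree. If $\kappa\ge3$, we bound these edges by $1/d$ and sum along the tree. By~\eqref{eq:entries}, the result is at most $2^\ell nd^{-3}$.

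If $\kappa\le2$, we sum out the vertices of degree two. This replaces each path by a product of copies of $D$ and $D^T$. What remains is a loop, a figure eight, a dumbbell or a theta graph, and the corresponding sums have the form
\[
\sum_iM_{ii},\qquad\sum_iM_{ii}M'_{ii},\qquad\sum_{i,j}M_{ii}M'_{ij}M''_{jj},\qquad\sum_{i,j}M_{ij}M'_{ij}M''_{ij}.
\]
Each of these is at most $n$ times the product of the operator norms of the matrices involved; for the last one, use $\sum_{i,j}M_{ij}^2\le n\|M\|^2$. Hence each is at most $n\rho^\ell$.
\end{proof}

\section{The resummed expansion}\label{sec:resum}

\subsection{Motivation and outline}\label{sec:motivation}

The number of graphs with $\ell$ edges grows factorially, so the estimates of Lemma~\ref{lem:low} cannot be summed over all $\ell$. We reorganize the series instead. View
\[
g:=t\begin{pmatrix}0&D\\D^T&0\end{pmatrix}
\]
as a direct interaction between $2n$ sites. A \emph{chain} is a path whose inner vertices have degree two, so that each of them is pivotal for the connection between the ends. Every inner vertex carries a factor $-1$. Splitting a chain at its first inner vertex shows that the sum $h$ over all chains solves the Ornstein-Zernike equation
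\begin{equation}\label{eq:OZE}
h=g-gh .
\end{equation}
The closed chains are the cycles, and their exponential is $\det(I-t^2D^TD)^{-1/2}$. We call chains and cycles the core of the expansion.

The other graphs have vertices of degree at least three, joined by lines $h$. The generating function of these vertices is $\frac{z^3}3-\frac{z^4}4+\dots=\log\omega(z)$, where
\[
\omega(z):=(1+z)\,\e^{-z+z^2/2}.
\]
So these graphs should add up to the expectation of $\prod_i\omega(X_i)$ for a Gaussian field $X$ with covariance $h$. This expectation is our shell function. Proposition~\ref{prop:resum} verifies the resulting identity directly, and Proposition~\ref{prop:shell} bounds the shell function.

\subsection{Core and shell}

Let $D=\sum_a\sigma_au_av_a^T$ be a singular value decomposition with $0<\sigma_a\le\rho$. The real vectors $u_a$ are orthonormal and have coordinate sum zero, and the same is true of the $v_a$. Let $\gamma=(\xi_a,\zeta_a)_a$ be a family of independent real standard Gaussian variables. We fix $t\in\C$ with $|t|\rho\le1/2$, together with a square root of $t$. Using principal branches, we put $p_a=(1+t\sigma_a)^{-1/2}$ and $q_a=(1-t\sigma_a)^{-1/2}$.

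\begin{definition}[Core field and shell function]\label{def:shell}
The \emph{core field} is the random vector
\[
X:=\Big(\sum_a\sqrt{t\sigma_a/2}\,(p_a\xi_a+\mathrm iq_a\zeta_a)\,u_a,\ \ \sum_a\sqrt{t\sigma_a/2}\,(p_a\xi_a-\mathrm iq_a\zeta_a)\,v_a\Big)\in\C^{2n}.
\]
The \emph{shell function} is $R(t):=\E\prod_{i=1}^{2n}\omega(X_i)$.
\end{definition}

We have $\E[XX^T]=(g-g^2)(I-g^2)^{-1}$, which is the solution $h$ of~\eqref{eq:OZE}. The diagonal of $h$ equals that of $-g^2(I-g^2)^{-1}$. With $r:=|t|\rho$, this and the parallelogram law give
\begin{equation}\label{eq:field}
\big|\E[X_i^2]\big|\le2r^2,\qquad\sum_i|X_i|^2=\sum_a|t|\sigma_a\big(|p_a|^2\xi_a^2+|q_a|^2\zeta_a^2\big)\le2r|\gamma|^2 .
\end{equation}

\begin{prop}[Resummation]\label{prop:resum}
For $|t|\rho\le1/2$, we have $Z(t)=R(t)\prod_a(1-t^2\sigma_a^2)^{-1/2}$.
\end{prop}
\begin{proof}
Let $X^0$ be defined like $X$, but with $p_a=q_a=1$. Then $\E[X^0(X^0)^T]=g$. The two diagonal blocks of $g$ vanish, so Wick's formula gives
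\[
Z(t)=\E\prod_{i=1}^{2n}(1+X^0_i).
\]
For a polynomial $Q$ and $|\arg p|<\pi/4$, rotating the contour shows that
\[
\int_\R Q(\xi)\,\e^{-\xi^2/2}\,d\xi=p\int_\R Q(p\xi)\,\e^{-p^2\xi^2/2}\,d\xi .
\]
We apply this with $p_a$ to $\xi_a$ and with $q_a$ to $\zeta_a$. The substitution turns $X^0$ into $X$, and it produces the factor $\prod_ap_aq_a=\prod_a(1-t^2\sigma_a^2)^{-1/2}$.

By the properties of $u_a$ and $v_a$, we have $\sum_iX_i=0$ and $\sum_iX_i^2=\sum_at\sigma_a(p_a^2\xi_a^2-q_a^2\zeta_a^2)$. Therefore
\[
\prod_i(1+X_i)\,\exp\Big(-\frac12\sum_a(p_a^2\xi_a^2+q_a^2\zeta_a^2)\Big)
=\prod_i\omega(X_i)\,\exp\Big(-\frac12\sum_a(\xi_a^2+\zeta_a^2)\Big).
\]
The left-hand side is absolutely integrable, and integrating the identity proves the claim.
\end{proof}

\subsection{Analysis of the shell function}

\begin{prop}[Bound on the shell function]\label{prop:shell}
There is an absolute constant $r_0\in(0,1/2]$ such that $|R(t)|\le\exp(Cnr^3)$ whenever $r=|t|\rho\le r_0$. Consequently,
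\begin{equation}\label{eq:main}
\big|Z(t)\,\e^{-\tau t^2/2}\big|\le\exp\big(Cn|t|^3\rho^3\big)\qquad\text{for all }t\in\C\text{ with }|t|\rho\le r_0 .
\end{equation}
\end{prop}

Each $X_i$ has size about $\sqrt r$, so estimating $|\log\omega(X_i)|$ would only give $\exp(Cnr^{3/2})$. The proof uses the cancellation in the mean of $\log|\omega(X_i)|$, and it controls the fluctuations through the gradient.

\begin{proof}
\underline{A smooth majorant.} Fix a smooth function $\chi$ on $[0,\infty)$ with $\chi(s)\ge\frac12\log s$, and with equality for $s\ge1/4$. Define
\[
f(z):=\chi(|1+z|^2)-\operatorname{Re}(z-z^2/2).
\]
Then $f\ge\log|\omega|$ on $\C$, with equality for $|z|\le1/2$. The gradient of $\chi(|1+z|^2)$ is bounded. Treating $|z|\le1/2$ and $|z|>1/2$ separately, we obtain for all $z\in\C$
\begin{equation}\label{eq:f}
\Big|f(z)-\operatorname{Re}\Big(\frac{z^3}3-\frac{z^4}4+\frac{z^5}5\Big)\Big|\le C|z|^6,\qquad|\nabla f(z)|^2\le C\psi(z),
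\end{equation}
where $\psi(z):=(\sqrt{1+|z|^2}-1)^2$. The function $\psi$ is convex, and it lies between $c\min(|z|^2,|z|^4)$ and $\min(|z|^2,|z|^4)$. With $V(\gamma):=\sum_if(X_i)$, we have $|R(t)|\le\E\,\e^{V}$.

\underline{The mean.} Regard $X$ as a vector in $\R^{4n}$. By~\eqref{eq:field}, the linear map $\gamma\mapsto X$ has norm at most $\sqrt{2r}$. So the covariance matrix of $X$ is at most $2rI$, and $\E|X_i|^6\le Cr^3$. The odd moments of $X_i$ vanish, and $\E[X_i^4]=3(\E[X_i^2])^2=O(r^4)$. Hence~\eqref{eq:f} gives $\E V\le Cnr^3$.

\underline{The fluctuations.} By the chain rule and~\eqref{eq:f}, we have $|\nabla V|^2\le Cr\sum_i\psi(X_i)$. Inequality~\eqref{eq:MP} yields
\[
\E\,\e^{V-\E V}\le\E\exp\Big(Cr\sum_i\psi(X_i)\Big).
\]
The function of $X$ on the right is convex. We can add an independent centered Gaussian vector to $X$ so that the covariance of the sum is exactly $2rI$. By Jensen's inequality, this does not decrease the expectation. Thus, with $Y$ standard Gaussian in $\R^2$,
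\[
\E\,\e^{V-\E V}\le\Big(\E\exp\big(Cr\,\psi(\sqrt{2r}\,Y)\big)\Big)^{2n}
\le\Big(1+Cr^3\,\E\big[|Y|^4\e^{Cr^2|Y|^2}\big]\Big)^{2n}\le\e^{Cnr^3},
\]
provided that $r_0$ is small. The second step uses $\e^y\le1+y\e^y$ and both upper bounds on $\psi$.

This proves the bound on $R$. Since $\prod_a(1-t^2\sigma_a^2)^{-1/2}=\exp(\tau t^2/2+O(nr^4))$, Proposition~\ref{prop:resum} now gives~\eqref{eq:main}.
\end{proof}

\subsection{Back to the permanent}\label{sec:per}

It remains to average over $t=n/U$. For $0\le\theta\le1/2$, the identity $\E\,\e^{\pm\theta U}=(1\mp\theta)^{-n-1}$ implies
\begin{equation}\label{eq:mgf}
\E\,\e^{\theta|U-n|}\le4\,\e^{n\theta^2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:per}]
Take $\rho_0\le r_0/4$. By~\eqref{eq:main}, we have $|Z|\le\e^{Cn\rho^2}$ on the circle of radius $4$. Since $Z$ is a polynomial of degree at most $n$, the maximum principle gives $|Z(t)|\le(t/4)^n\e^{Cn\rho^2}$ for $t\ge4$. If $\rho_0$ is small enough, it follows that
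\begin{equation}\label{eq:smallU}
\E\big[|Z(n/U)|;\,U<n/4\big]\le\e^{Cn\rho^2}\frac{(n/4)^n}{n!}\le\e^{Cn\rho^2}(\e/4)^n\le\e^{-n/4}.
\end{equation}
For $U\ge n/4$, we have $|(n/U)^2-1|\le20|U-n|/n$. Then~\eqref{eq:main} gives
\begin{equation}\label{eq:largeU}
|Z(n/U)|\le\exp\Big(\frac\tau2+\frac{10\tau}n|U-n|+Cn\rho^3\Big).
\end{equation}
We apply~\eqref{eq:mgf} with $\theta=10\tau/n\le10\rho^2$, noting that $n\theta^2\le Cn\rho^3$. Observation~\ref{obs:gamma} finishes the proof.
\end{proof}

When $n\rho^3$ is small, the upper bound~\eqref{eq:main} also keeps $Z$ away from zero on a large disc. This leads to a two-sided estimate.

\begin{prop}[The permanent in the dense range]\label{prop:dense}
Let $n^{9/10}\le d\le n$ and $\rho:=d^{-1}\sqrt n\log^2n$. If $A\in\reg_d$ and $D=A/d-J$ satisfies $\|D\|\le\rho$, then
\[
\per A=d^n\frac{n!}{n^n}\exp\Big(\frac\tau2+\frac{\tau(\tau-1)}{6n}+\frac14\Big(\tr(D^TD)^2-\frac{2\tau^2}n\Big)+O(n\rho^5)\Big).
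\]
\end{prop}
\begin{proof}
Put $\delta:=n\rho^5=n^{7/2}d^{-5}\log^{10}n$. We will use that $\tau\le n/d\le n^{1/10}$, that $n\rho^3\le1$, and that $d^{-2}\le\rho^4$. Moreover, each of
\[
n^{-2},\qquad nd^{-3},\qquad \tau^4n^{-2},\qquad\tau^3n^{-3/2}\log^3n
\]
is $O(\delta)$.

Let $T:=n^{-1/3}/\rho\ge n^{1/15}/\log^2n$. By~\eqref{eq:main}, the function $Z(t)\e^{-\tau t^2/2}$ is bounded by a constant on $|t|\le T$, and it equals $1$ at $t=0$. By Schwarz's lemma, it stays within $1/2$ of $1$ on $|t|\le cT$. So its logarithm is analytic and bounded by $1$ on that disc, and Cauchy's estimate gives $|b_\ell|\le(cT)^{-\ell}$ for $\ell\ge3$. For $|t|\le2$, the terms of $\log Z$ with $\ell\ge31$ therefore sum to $O(T^{-31})=O(n^{-2})$. Lemma~\ref{lem:low} handles $5\le\ell\le30$, and we obtain
\begin{equation}\label{eq:logZ}
\log Z(t)=\frac\tau2t^2+b_3t^3+b_4t^4+O(\delta)\qquad(|t|\le2).
\end{equation}

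Now let $t=n/U$, $y:=t^2-1$ and $\mathcal A:=\{|U-n|\le\sqrt n\log n\}$. By~\eqref{eq:mgf} and Markov's inequality, $\p(\mathcal A^c)\le4\exp(-\frac14\log^2n)$. Combining~\eqref{eq:smallU}, \eqref{eq:largeU} and~\eqref{eq:mgf} with the Cauchy-Schwarz inequality, we get
\[
\E\big[|Z(t)|;\mathcal A^c\big]=O(n^{-2}\e^{\tau/2}).
\]
On $\mathcal A$, both $t-1$ and $y$ are $O(n^{-1/2}\log n)=O(\rho)$. Lemma~\ref{lem:low} shows that $b_3$ and $b_4$ are $O(n\rho^4)$. Hence~\eqref{eq:logZ} gives
\[
Z(t)=\e^{\tau/2+b_3+b_4}\Big(1+\frac{\tau y}2+\frac{\tau^2y^2}8+O(\delta)\Big)\qquad\text{on }\mathcal A.
\]
From $\E\,t^\ell=n^\ell/(n)_\ell$, we find $\E y=1/n+O(n^{-2})$ and $\E y^2=4/n+O(n^{-2})$. Since $\E\,t^8\le C$, restricting these expectations to $\mathcal A$ changes them by $O(n^{-2})$. As $\tau^2n^{-2}\le nd^{-3}$, we conclude that
\[
\log\E Z(n/U)=\frac\tau2+b_3+b_4+\frac{\tau^2+\tau}{2n}+O(\delta).
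\]
Finally, we insert the values of $b_3$ and $b_4$ and use Observation~\ref{obs:gamma}.
\end{proof}

\section{Latin rectangles}\label{sec:rect}

We show that the leftover of a random rectangle satisfies the hypothesis of Proposition~\ref{prop:dense}. The comparison with a random graph by means of~\eqref{eq:flat} follows~\cite{MW99,KS18}.

\begin{lemma}[Typical leftovers]\label{lem:typical}
Let $d$ and $\rho$ be as in Proposition~\ref{prop:dense}. Let $A$ be the leftover of a uniformly random $(n-d)\times n$ Latin rectangle, and let $D=A/d-J$. With probability at least $1-\e^{-2n}$,
\begin{equation}\label{eq:typical}
\|D\|\le\rho\qquad\text{and}\qquad\Big|\tr(D^TD)^2-\frac{2\tau^2}n\Big|\le Cn^{5/4}d^{-5/2}\log^2n .
\end{equation}
\end{lemma}
\begin{proof}
Let $\p_0$ be the law under which the entries of $A$ are independent Bernoulli variables with mean $d/n$. We keep the notation $D=A/d-J$ and $\tau=n/d-1$ under $\p_0$.

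\underline{Comparison.} We first claim that $\p_0(\reg_d)\ge\e^{-Cn\log n}$. Group the matrices with $nd$ ones according to their row and column sums. Suppose that one row sum exceeds another by at least two. Fix the other rows and the column sums, and let $s$ be the number of columns in which the two rows differ. The number of ways to fill in the two rows is then $\binom sa$ for some $a\ge s/2+1$. Moving one unit from the larger row sum to the smaller one turns this into $\binom s{a-1}\ge\binom sa$. The same argument applies to columns, so $\reg_d$ is the largest of the at most $(n+1)^{2n}$ groups. The most likely number of ones is $nd$, so it has probability at least $1/(n^2+1)$. The claim follows.

A given $A\in\reg_d$ is the leftover of exactly $F(nJ-A)$ rectangles, and $\p_0$ is constant on $\reg_d$. By~\eqref{eq:flat} and the claim, the probability of any event for the leftover is at most $\e^{Cn\log^2n}$ times its probability under $\p_0$. It thus suffices to show that~\eqref{eq:typical} fails with $\p_0$-probability at most $\exp(-cn\log^4n)$. Note that $\rho^2d^2=n\log^4n$.

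\underline{The norm.} Under $\p_0$, the entries of $D$ are independent, have mean zero and variance $\tau/n^2$, and lie in an interval of length $1/d$. For unit vectors $x,y$, Hoeffding's inequality gives $\p_0(x^TDy\ge\rho/2)\le\exp(-\rho^2d^2/2)$. A union bound over a $\frac14$-net of the sphere with at most $9^n$ points gives $\p_0(\|D\|>\rho)\le9^{2n}\exp(-\rho^2d^2/2)$.

\underline{The trace.} The Schatten norm $N:=(\tr(D^TD)^2)^{1/4}$ is a convex function of $A$, with Euclidean Lipschitz constant $1/d$. Expanding the trace, we find
\[
\mu^4:=\E_0N^4=2n^2(n-1)\frac{\tau^2}{n^4}+n^2\,\E_0D_{11}^4=\frac{2\tau^2}n+O(nd^{-3}).
\]
By Talagrand's inequality, the median of $N$ is within $C/d$ of $\mu$, and $\p_0(|N-\mu|>2\rho)\le4\exp(-\rho^2d^2/4)$. Both $\mu$ and $\rho$ are $O(n^{1/4}d^{-1/2})$. So $|N-\mu|\le2\rho$ implies $|N^4-\mu^4|\le C\rho\,n^{3/4}d^{-3/2}$, which gives the second bound in~\eqref{eq:typical}.
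\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rect}]
Every $A\in\reg_d$ satisfies $\per A\le d^n\le\e^nd^nn!/n^n$. Hence the leftovers that violate~\eqref{eq:typical} contribute at most $\e^{-n}d^nn!/n^n$ to~\eqref{eq:step}. By Proposition~\ref{prop:dense} and Lemma~\ref{lem:typical}, for $d\ge n^{9/10}$,
\[
\frac{L(n-d+1,n)}{L(n-d,n)}=d^n\frac{n!}{n^n}\exp\Big(\frac\tau2+\frac{\tau(\tau-1)}{6n}+O\big((n^{7/2}d^{-5}+n^{5/4}d^{-5/2})\log^{10}n\big)\Big),
\]
where $\tau=n/d-1$. We multiply these identities over $m<d\le n$, where $m:=n-k\ge n^{9/10}$. The prefactors give $(n!)^k((n)_k/n^k)^n$, and the errors sum to $O(n^{-1/10}\log^{10}n)$. Furthermore,
\begin{align*}
\sum_{d=m+1}^n\frac\tau2&=\frac n2\log\frac nm-\frac k2-\frac k{4m}+O\Big(\frac n{m^2}\Big),\\
\sum_{d=m+1}^n\frac{\tau(\tau-1)}{6n}&=\frac k{6m}-\frac12\log\frac nm+\frac k{3n}+O\Big(\frac n{m^2}\Big).
\end{align*}
Adding these two lines gives the stated formula.
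\end{proof}

\section{The last rows}\label{sec:square}

Let $m:=\lceil n^{9/10}\rceil$. Let $P_1,\dots,P_n$ be the rows of a uniformly random Latin square, and put $A_d:=P_{n-d+1}+\dots+P_n$. The next proposition says that Schrijver's lower bound is nearly attained by the matrices $A_1,\dots,A_m$.

\begin{prop}[The last rows]\label{prop:last}
We have
\[
\sum_{d=1}^m\big(\E\log\per A_d-n\beta(d)\big)\le Cn^{9/10}\log^{3/2}n .
\]
\end{prop}

This follows by summing the bounds of the next two lemmas over $d$. Both lemmas rely on the exchangeability of the rows. The first one uses that a random subset of the rows defines an expander, in the spirit of Alon and Roichman~\cite{AR94}.

\begin{lemma}[Intermediate degrees]\label{lem:middle}
For $n^{1/5}<d\le m$,
\[
\E\log\per A_d\le n\beta(d)+C\log n+Cn\Big(\frac{\log n}d\Big)^{3/2}.
\]
\end{lemma}
\begin{proof}
Condition on the unordered set of rows, and list it as $Q_1,\dots,Q_n$. Then $A_d$ is the sum of the $Q_i$ over a uniformly random $d$-subset of indices. Let $\varepsilon_i$ be independent Bernoulli variables with mean $d/n$, and put $Y_i:=(\varepsilon_i-d/n)(Q_i-J)$. Since $\sum_i(Q_i-J)=0$, the matrix $A_d-dJ$ has the law of $\sum_iY_i$ conditioned on $\sum_i\varepsilon_i=d$. The latter event has probability at least $1/(n+1)$.

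As $\|Q_i-J\|\le1$, we may apply~\eqref{eq:Bernstein} with $v=d$ and $s=10\sqrt{d\log n}\le d$. It shows that, with probability at least $1-n^{-30}$,
\[
\|A_d/d-J\|\le\rho:=10\sqrt{(\log n)/d}.
\]
On this event, Theorem~\ref{thm:per} gives
\[
\log\per A_d\le n\Big(\log d-1+\frac1{2d}\Big)+C\log n+Cn\rho^3 .
\]
Off this event, the bound $\log\per A_d\le n\log d$ is larger by at most $n$. We conclude with~\eqref{eq:beta}.
\end{proof}

\begin{lemma}[Small degrees]\label{lem:small}
For $d\le n^{1/5}$, we have $\E\log\per A_d\le n\beta(d)+Cd\sqrt n\log n$.
\end{lemma}
\begin{proof}
The case $d=1$ is trivial, so let $d\ge2$.

\underline{A few rows are almost independent.} Let $k:=\lceil\sqrt n\log n\rceil$. By~\eqref{eq:flat}, the first $k$ rows equal any given rectangle with probability at most $\e^{Cn\log^2n}/L(k,n)$. By~\eqref{eq:known},
\[
L(k,n)\ge(n!)^k\big((n)_k/n^k\big)^n\ge(n!)^k\e^{-k^2}.
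\]
Hence $\Ent(P_1,\dots,P_k)\ge k\log n!-Cn\log^2n$. Exchangeability now gives
\[
\Ent(P_{n-d+1},\dots,P_n)\ge\frac dk\Ent(P_1,\dots,P_k)\ge d\log n!-Cd\sqrt n\log n .
\]
Let $B$ be a sum of $d$ independent uniformly random permutation matrices. By~\eqref{eq:Gibbs},
\[
\E\log\per A_d\le Cd\sqrt n\log n+\log\E\per B .
\]

\underline{The independent model.} This first moment computation is known; see~\cite{FKM08}. We expand $\per B$ according to the number $n_i$ of entries that are taken from the $i$-th summand, and obtain
\[
\E\per B=n!\sum_{n_1+\dots+n_d=n}\frac{n!}{\prod_in_i!}\prod_{i=1}^d\frac{(n-n_i)!}{n!}.
\]
Put $\vartheta(x):=(1-x)\log(1-x)-x\log x$ and $x_i:=n_i/n$. By Stirling's bounds, each of the at most $(n+1)^d$ terms is at most $(\e\sqrt n)^d\exp(n\sum_i\vartheta(x_i))$.

We claim that $\sum_i\vartheta(x_i)\le d\,\vartheta(1/d)=\beta(d)$; this is a special case of a concavity result of Vontobel~\cite{Von13}. The function $\vartheta$ is concave on $[0,1/2]$, so the claim holds if all $x_i\le1/2$. Otherwise, say $x_1=1-y$ with $y<1/2$. Since $\vartheta(1-y)=-\vartheta(y)$, the sum is at most
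\[
(d-1)\,\vartheta\Big(\frac y{d-1}\Big)-\vartheta(y).
\]
By concavity, this expression is non-decreasing in $y\in[0,1/2]$. Its value at $y=1/2$ is covered by the first case, which proves the claim. Therefore $\log\E\per B\le n\beta(d)+Cd\log n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:square}]
Given the first $n-d$ rows, the next row takes at most $\per A_d$ values. The chain rule for entropy gives
\[
\log L(n)=\Ent(P_1,\dots,P_n)\le\log L(n-m,n)+\sum_{d=1}^m\E\log\per A_d .
\]
In the other direction, Schrijver's bound and~\eqref{eq:step} give
\begin{equation}\label{eq:lower}
\log L(n-j,n)\ge\log L(n-j',n)+n\sum_{j<d\le j'}\beta(d)\qquad(0\le j\le j'\le n).
\end{equation}
We take $j=0$ and $j'=m$, and we use Proposition~\ref{prop:last} and~\eqref{eq:beta}. The result is
\begin{equation}\label{eq:reduce}
\log L(n)=\log L(n-m,n)+n\log\frac{(m!)^2}{m^m}+O\big(n^{9/10}\log^{3/2}n\big).
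\end{equation}
By Theorem~\ref{thm:rect},
\[
\log L(n-m,n)=(2n-m)\log n!-n\log m!-n(n-m)\log n+\frac n2\log\frac nm-\frac n2+O(m).
\]
Stirling's formula gives
\[
n\log\frac{m!}{m^m}=-nm+\frac n2\log(2\pi m)+O(n/m),\qquad m\log n!=mn\log n-mn+O(m\log n).
\]
Inserting these three estimates into~\eqref{eq:reduce}, we arrive at
\[
\log L(n)=2n\log n!-n^2\log n+\frac n2\log(2\pi n)-\frac n2+O\big(n^{9/10}\log^{3/2}n\big).
\]
Another application of Stirling's formula proves the first statement.

For the second statement, we apply~\eqref{eq:lower} to the pairs $(0,j)$ and $(j,m)$. By~\eqref{eq:reduce}, the resulting upper and lower bounds on $\log L(n-j,n)$ differ by $O(n^{9/10}\log^{3/2}n)$.
\end{proof}

\section{Discussion}\label{sec:discussion}

\subsection{Connections to the direct-connectedness function}
Our proofs use no theorem of~\cite{JKM}, but they resemble that paper in the order of operations. Graphs with a dangling part cancel first, as in Proposition~\ref{prop:graphs}. The part of the expansion that is strung along pivotal points is then summed into a positive object. Absolute values are taken only after the rest has been summed too. In~\cite{JKM}, the last step is carried out with laces and the BK inequality; here it is carried out with~\eqref{eq:MP}.

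The resummation is essential for Theorem~\ref{thm:square}. The proof of Proposition~\ref{prop:dense} gives convergence of the series for $\log Z$ only when $|t|\rho\le cn^{-1/3}$. By contrast, the bound~\eqref{eq:main} holds up to $|t|\rho=r_0$, and Lemma~\ref{lem:middle} needs this larger domain.

\subsection{Connections to other estimates of permanents}
The row-by-row scheme~\eqref{eq:step} is the one used by Godsil and McKay~\cite{GM90}, who evaluate the permanent through an integral of the rook polynomial. The determinant in Proposition~\ref{prop:resum} is McCullagh's approximation~\cite{McC14} for doubly stochastic matrices with entries of order $1/n$. Gaussian representations of permanents are classical; see Barvinok's book~\cite{Bar16}, which also develops the method of truncating the logarithm of a polynomial in a zero-free disc. Han and Niles-Weed~\cite{HN24} use Gaussian integrals to bound permanents of positive semidefinite doubly stochastic matrices in terms of their spectrum.

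Theorem~\ref{thm:per} needs neither positivity nor bounds on the entries, and its error term has the right order. Indeed, for $D=\rho(I-J)$ we have
\[
\frac{n^n}{n!}\per(J+D)=(1-\rho)^n\sum_{j=0}^n\frac1{j!}\Big(\frac{n\rho}{1-\rho}\Big)^j .
\]
For small fixed $\rho$, the logarithm of this quantity is $n\big(\frac12\rho^2+\frac23\rho^3+O(\rho^4)\big)+o(1)$.

\subsection{What remains open}\label{sec:open}
We have not optimized the exponent $9/10$. A relative error $o(1)$ for $L(n)$, however, requires more than better bookkeeping. For bounded $d$, the permanent of $A_d$ is sensitive to the number of short cycles in the corresponding graph. One would therefore need the law of these numbers in a random Latin square, and the entropy estimate of Lemma~\ref{lem:small} is too coarse to determine it.

\begin{thebibliography}{99}\small
\bibitem{AR94} N. Alon and Y. Roichman. Random Cayley graphs and expanders. \emph{Random Structures Algorithms} 5 (1994), 271--284.
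\bibitem{Bar16} A. Barvinok. \emph{Combinatorics and Complexity of Partition Functions}. Springer, 2016.
\bibitem{Bre73} L. M. Bregman. Some properties of nonnegative matrices and their permanents. \emph{Soviet Math. Dokl.} 14 (1973), 945--949.
\bibitem{Ego81} G. P. Egorychev. The solution of van der Waerden's problem for permanents. \emph{Adv. Math.} 42 (1981), 299--305.
\bibitem{EK46} P. Erd\H os and I. Kaplansky. The asymptotic number of Latin rectangles. \emph{Amer. J. Math.} 68 (1946), 230--236.
\bibitem{Fal81} D. I. Falikman. Proof of the van der Waerden conjecture regarding the permanent of a doubly stochastic matrix. \emph{Math. Notes} 29 (1981), 475--479.
\bibitem{FKM08} S. Friedland, E. Krop and K. Markstr\"om. On the number of matchings in regular graphs. \emph{Electron. J. Combin.} 15 (2008), R110.
\bibitem{GM90} C. D. Godsil and B. D. McKay. Asymptotic enumeration of Latin rectangles. \emph{J. Combin. Theory Ser. B} 48 (1990), 19--44.
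\bibitem{Gur08} L. Gurvits. Van der Waerden/Schrijver-Valiant like conjectures and stable (aka hyperbolic) homogeneous polynomials: one theorem for all. \emph{Electron. J. Combin.} 15 (2008), R66.
\bibitem{Han78} T. S. Han. Nonnegative entropy measures of multivariate symmetric correlations. \emph{Inform. and Control} 36 (1978), 133--156.
\bibitem{HN24} Y. Han and J. Niles-Weed. Approximate independence of permutation mixtures. arXiv:2408.09341.
\bibitem{JKM} S. Jansen, L. Kolesnikov and K. Matzke. The direct-connectedness function in the random connection model. arXiv:2010.03826.
\bibitem{KS18} M. Kwan and B. Sudakov. Intercalates and discrepancy in random Latin squares. \emph{Random Structures Algorithms} 52 (2018), 181--196.
\bibitem{vLW} J. H. van Lint and R. M. Wilson. \emph{A Course in Combinatorics}, 2nd edition. Cambridge University Press, 2001.
\bibitem{McC14} P. McCullagh. An asymptotic approximation for the permanent of a doubly stochastic matrix. \emph{J. Stat. Comput. Simul.} 84 (2014), 404--414.
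\bibitem{MW99} B. D. McKay and I. M. Wanless. Most Latin squares have many subsquares. \emph{J. Combin. Theory Ser. A} 86 (1999), 323--347.
\bibitem{MW05} B. D. McKay and I. M. Wanless. On the number of Latin squares. \emph{Ann. Comb.} 9 (2005), 335--344.
\bibitem{Pis86} G. Pisier. Probabilistic methods in the geometry of Banach spaces. In \emph{Probability and Analysis}, Lecture Notes in Math. 1206, Springer, 1986, 167--241.
\bibitem{Sch98} A. Schrijver. Counting 1-factors in regular bipartite graphs. \emph{J. Combin. Theory Ser. B} 72 (1998), 122--135.
\bibitem{Ste78} C. M. Stein. Asymptotic evaluation of the number of Latin rectangles. \emph{J. Combin. Theory Ser. A} 25 (1978), 38--49.
\bibitem{Tal95} M. Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. \emph{Publ. Math. IH\'ES} 81 (1995), 73--205.
\bibitem{Tim02} A. N. Timashov. On permanents of random doubly stochastic matrices and asymptotic estimates of the numbers of Latin rectangles and Latin squares. \emph{Discrete Math. Appl.} 12 (2002), 431--452.
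\bibitem{Tro12} J. A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12 (2012), 389--434.
\bibitem{Von13} P. O. Vontobel. The Bethe permanent of a nonnegative matrix. \emph{IEEE Trans. Inform. Theory} 59 (2013), 1866--1901.
\bibitem{Yam51} K. Yamamoto. On the asymptotic number of Latin rectangles. \emph{Japan. J. Math.} 21 (1951), 113--119.
\end{thebibliography}

\end{document}
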